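\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=2.9cm,right=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{recentprogress}{Recent Progress}
\newtheorem{defi}{Definition}
\newtheorem{claim}{Claim}
\newcommand{\GEH}{\mathrm{GEH}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\one}{\mathbf{1}}

\title{\large\bfseries\MakeUppercase{Twin primes from a uniform Elliott--Halberstam conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generalized Elliott--Halberstam conjecture gives $H_1=\liminf(p_{n+1}-p_n)\le 6$, and the parity barrier stops sieve methods there. We show that a mildly uniform version of the conjecture, for small residues only, gives $H_1=2$. It is enough that equidistribution to level $x^{1-\varepsilon}$, with a saving of $\exp(-\frac12(\log\log x)^4)$, sets in by
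\[ x=\exp\exp(c_0/\varepsilon), \]
where $c_0>0$ is an absolute constant. If the level $x^{1-c_0/\log\log x}$ is available for all large $x$, the Hardy--Littlewood asymptotic formula follows for every even shift. No hypothesis on correlations of the M\"obius function or on zeros of $L$-functions is used.
\end{abstract}

\section{Introduction}

Let $H_m:=\liminf_{n\to\infty}(p_{n+m}-p_n)$. The twin prime conjecture says that $H_1=2$. Zhang \cite{Zhang} proved that $H_1$ is finite, Maynard \cite{Maynard} did so for every $H_m$, and Polymath8b \cite{PM8b} reached $H_1\le246$. The same project proved $H_1\le6$ under the generalized Elliott--Halberstam conjecture, and gave a heuristic parity argument that sieve methods cannot get further from that conjecture.

Conditional approaches to $H_1=2$ have therefore added information of another kind. Heath-Brown \cite{HB} assumes Siegel zeros. Friedlander and Iwaniec \cite{FI} require a bilinear estimate for the sifted sequence itself. Murty and Vatwani \cite{MV} assume that $\Lambda(n)\mu(n+h)$ is equidistributed in progressions. Here we ask whether a more uniform form of the distribution hypothesis is enough by itself. We show that it is. Our results are conditional, and they do not improve any unconditional bound for $H_m$.

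\begin{recentprogress}
Stadlmann \cite{Stadlmann} has proved $H_1\le240$. Lewulis \cite{Lewulis} lowered the bounds for $H_2,\dots,H_5$ and lists further preprints. He also shows that his weights come within a small additive constant of the limit of the Maynard--Tao sieve, which motivates a search for gains outside the sieve. Lau \cite{Lau} deduced from the Elliott--Halberstam conjecture that every non-negative real is a limit point of normalized prime gaps.

There has also been much progress on correlations of multiplicative functions \cite{MR,Tao,Pilatte,Shifted}. By the reduction in \cite{MV}, a level of distribution $x/z$ leaves one needing to save $(\log z)^2$ in sums of $\mu$ over shifted primes. A saving of a small power of $\log x$ is therefore useful only when $\log z$ is a small power of $\log x$. We allow $\log z\asymp\log x/\log\log x$.
\end{recentprogress}

\subsection*{From distribution to prime pairs}

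As in \cite{Drappeau}, we put the characters of small conductor into the main term. Then no Siegel--Walfisz condition on the coefficients is needed.

\begin{defi}[Discrepancy]
For $f$ finitely supported and $(a,q)=1$, put
\[ \Delta_R(f;q,a):=\sum_{n\equiv a\,(q)}f(n)-\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \operatorname{cond}\chi\le R}}\overline{\chi}(a)\sum_nf(n)\chi(n). \]
\end{defi}

\begin{claim}[Generalized Elliott--Halberstam inequality at height $x$]
Let $R:=\exp((\log\log x)^4)$. For every integer $a$ with $0<|a|\le R$,
\begin{equation}\label{GEH}
\sum_{\substack{q\le x^{1-\varepsilon}\\(q,a)=1}}\max_{y\le x}\big|\Delta_R(f\one_{[1,y]};q,a)\big|\le xR^{-1/2}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item $f=\Lambda\chi$, where $\chi$ is a character of modulus at most $R$;
\item $f=\alpha*\beta$, where $|\alpha|\le\one_{[1,M]}$, $|\beta|\le\one_{[1,N]}$, $MN\le x$ and $M,N\le x^{19/20}$.
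\end{enumerate}
We call this statement $\GEH[x,\varepsilon]$. Let $x_0(\varepsilon)\le\infty$ be the infimum of the $x_0$ such that it holds for all $x\ge x_0$.
\end{claim}

For $\varepsilon>1/2$ the large sieve gives $x_0(\varepsilon)<\infty$. Finiteness for every $\varepsilon>0$ is a version of the conjecture in \cite{PM8b}. It asks for a somewhat better saving than a power of $\log x$, but it involves only one small residue at a time. Our main result says that a doubly exponential bound for $x_0(\varepsilon)$ gives twin primes. For even $h$ write
\[ \mathfrak S(h):=2\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big)\prod_{p\mid h,\ p>2}\frac{p-1}{p-2}. \]

\begin{thm}\label{main}
There is an absolute constant $c_0>0$ such that the following hold for every even $h>0$.
\begin{enumerate}
\item If $x_0(\varepsilon)<\exp\exp(c_0/\varepsilon)$ for arbitrarily small $\varepsilon$, then $p_{n+1}-p_n=h$ infinitely often. In particular $H_1=2$.
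\item If $\GEH[x,c_0/\log\log x]$ holds for all large $x$, then
\[ \#\{p_n\le X: p_{n+1}-p_n=h\}=(\mathfrak S(h)+o(1))\frac{X}{\log^2X}. \]
\end{enumerate}
\end{thm}

At this level each progression has at least $x^{c_0/\log\log x}$ terms. This is far from the range of the irregularities found in \cite{FGHM}, and square-root cancellation would give much more than \eqref{GEH}. Theorem \ref{main} follows from a statement about a single height.

\begin{thm}\label{local}
For every $A\ge1$ there are $B,c>0$ with the following property. Let $X$ be large, put $x=X(\log X)^{B+1}$, and assume $\GEH[x,c/\log\log x]$. Then, uniformly for even $0<h\le(\log X)^A$,
\[ \sum_{X/2<n\le X}\Lambda(n)\Lambda(n+h)=\mathfrak S(h)\frac X2+O_A\Big(\frac X{(\log X)^A}\Big). \]
\end{thm}

\subsection*{Sources of the improvement}

The proof has three steps.
\begin{enumerate}
\item At level $x^{1-\varepsilon}$, Bombieri's asymptotic sieve \cite{Bombieri} exchanges a prime for a product of two primes, with a change of sign and an error that tends to $0$ with $\varepsilon$. We iterate an algebraic identity to make the error exponentially small in $1/\varepsilon$. We also show that a product of two primes is negligible when they carry different characters. This last point uses the repulsion between characters familiar from the work of Granville and Soundararajan \cite{GS}.
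\item After splitting both primes we face the equation $m_1d_2-m_2d_1=h$. For fixed $(d_1,d_2)$, any two solutions have determinant $kh$ for some integer $k$. So Cauchy's inequality creates an average over shifts, at the price of a congruence modulo $k$. The first step removes this congruence. Here the argument leaves the framework of the parity barrier. The aim of trading a fixed shift for an average comes from \cite{Tao}. As I recall, treating a bilinear sum as a sum over pairs of lattice vectors with given determinant is also the starting point of OpenAI's 2026 preprints on shifted primes.
\item The average over shifts is a mean square in very short intervals. We bound it with Dirichlet polynomials, in the manner of \cite{MR}, using the first step to change the lengths of the two factors.
\end{enumerate}

\subsection*{AI declaration}
This paper was written by an AI model. No machine computation is used.

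\section{Initial reduction}

In this section we turn \eqref{GEH} into a Type I estimate. Fix $A\ge1$ and put $B:=2000(A+3)$ and $c:=1/(10^6KB)$, where $K\ge16$ is an absolute constant chosen in Section \ref{sec_split}. For large $X$ set
\[ L:=\log X,\quad x:=XL^{B+1},\quad w:=e^{\sqrt L},\quad \ell:=\frac{3cL}{\log L},\quad z:=e^{\ell}. \]
We assume $\GEH[x,c/\log\log x]$ throughout. Its level is $Q:=x^{1-c/\log\log x}=xz^{-1/3+o(1)}$. Implied constants may depend on $A$, unless called absolute. A bound containing $D$ holds for every fixed $D>0$, with a constant depending on $D$.

Call $n$ \emph{rough} if it has no prime factor $p\le w$, and let $\one^*$ be the indicator of the rough numbers. Put
\[ \Lambda^*:=\Lambda\one^*,\qquad \Lambda^\sharp:=\prod_{p\le w}(1-1/p)^{-1}\,\one^*,\qquad \tL:=\Lambda^*-\Lambda^\sharp. \]
We use two consequences of the fundamental lemma of the sieve \cite[Chapter 6]{IK}. There are weights $|\lambda_b|\le1$, supported on $w$-smooth $b\le z^{1/2}$, with
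\begin{equation}\label{FL1}
\sum_{t\le y}\Big|\one^*(t)-\sum_{b\mid t}\lambda_b\Big|\ll ye^{-L^{1/3}}\qquad(y\ge z).
\end{equation}
Also, for $q\le X^2$ and $(a,q)=1$,
\begin{equation}\label{FL2}
\sum_{n\le y,\ n\equiv a\,(q)}\Lambda^\sharp(n)=\frac y{\varphi(q)}\big(1+O(e^{-L^{1/3}})\big)+O(z^{1/5}).
\end{equation}

Call a primitive character of conductor at most $R^2$ \emph{exceptional} if its $L$-function has a real zero larger than $1-L^{-1/2}$. By the theorems of Landau--Page and Siegel there is at most one, and its conductor is $\gg L^D$. Let $\chi$ have modulus at most $R^2$ and not be induced by it. The prime number theorem for characters \cite[Chapter 5]{IK} and \eqref{FL2} give
\begin{equation}\label{PNT}
\sum_{n\le y}f(n)\chi(n)=\one_{\chi\text{ principal}}\,y+O(ye^{-L^{1/3}})\qquad\big(f\in\{\Lambda^*,\Lambda^\sharp\},\ X^{1/20}\le y\le X^2\big).
\end{equation}

\begin{defi}[Windows and test functions]
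A \emph{window} is a smooth function $W$, supported in a subinterval of $[L/15,2L]$ of length at most $20$, with $W^{(j)}\ll_jL^{Bj}$ for $j\ge0$. For any function $W$ write $\Lambda_W(n):=\Lambda^*(n)W(\log n)$ and $\tL_W(n):=\tL(n)W(\log n)$. A \emph{test function} is the restriction to an interval $[1,y]$ of
\[ \tL_W\chi\qquad\text{or}\qquad\Lambda_{W_1}\chi_1*\tL_{W_2}\chi_2. \]
Here $W,W_1,W_2$ are windows, $\operatorname{supp}W$ and $\operatorname{supp}W_1+\operatorname{supp}W_2$ lie in $[0,\log x]$, and the characters have a common modulus at most $L^B$.
\end{defi}

\begin{defi}[Equivalence]
Put $\langle f,F\rangle_a:=\sum_nf(n)F(n+a)$. We write $f\sim g$ if $\langle f-g,F\rangle_a\ll XL^{-2B}$ for all test functions $F$ and all $0<|a|\le L^B$.
\end{defi}

We use the norms $\|f\|_p:=(\sum_{n\le X^2}|f(n)|^p/n)^{1/p}$ for $p=1,2$. Note that $\|f*g\|_1\le\|f\|_1\|g\|_1$. A test function is supported on rough numbers up to $x$ and is $O(L^2)$, so
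\begin{equation}\label{trivial}
\langle f,F\rangle_a\ll xL^2\|f\|_1.
\end{equation}

\begin{lemma}[Type I estimate]\label{typeI}
Let $g$ be supported on rough numbers, and let $\chi$ have modulus at most $L^B$. Let $\theta$ vanish on $[1,z)$ and have supremum and total variation at most $1$ on $[1,X^2]$. Then for every test function $F$ and $0<|a|\le L^B$,
\[ \langle g*(\one^*\chi\theta),F\rangle_a\ll X\big(L^{-D}\|g\|_1+R^{-1/5}\|g\|_2\big). \]
\end{lemma}

\begin{proof}
We have $g*(\one^*\chi\theta)=\chi\cdot(g\overline\chi*\one^*\theta)$. For rough $m$, the function $\chi(m-a)$ is a combination of at most $L^B$ characters in $m$, with coefficients bounded by $1$. So we may take $\chi=1$, provided we allow moduli up to $L^{2B}$ in $F$.

Replacing $\one^*$ by the sieve weights in \eqref{FL1} costs $O(xL^2e^{-L^{1/3}}\|g\|_1)$. By partial summation, what remains is
\begin{equation}\label{typeIsum}
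\ll\sum_{d\le2x/z}|g(d)|\sum_b|\lambda_b|\,\mathcal E(db),\qquad\mathcal E(q):=\max_y\Big|\sum_{n\le y,\ n\equiv a\,(q)}F(n)\Big|.
\end{equation}
The products $q=db$ are distinct and at most $Q$. If $(q,a)>1$ then $\mathcal E(q)=0$, because $|a|<w$. We claim that otherwise
\begin{equation}\label{Eq}
\mathcal E(q)\ll\mathcal E_1(q)+\frac{xL^{O(1)}}{\varphi(q)}\big(e^{-L^{1/4}}+\one_{r\mid q}\big),\qquad\sum_{q\le Q}\mathcal E_1(q)\ll xL^{O(1)}R^{-1/2},
\end{equation}
where $L^D\ll r\le R$, or the term with $r$ is absent.

Suppose first that $F$ is a convolution. Both factors have length at most $x^{19/20}$, so \eqref{GEH} bounds the contribution of $\Delta_R$. There remain at most $R^2$ characters $\chi'$ modulo $q$ of conductor at most $R$. On rough numbers $\chi'$ differs from its primitive character only at multiples of the $O(L)$ primes $p>w$ dividing $q$. This changes $\sum F\chi'$ by $O(xL^3/w)$. We then apply \eqref{PNT} and partial summation to the factor $\tL_{W_2}\chi_2\chi'$. This works unless $\chi_2\chi'$ is induced by the exceptional character. That happens for at most one primitive $\chi'$, and its conductor $r$ is $\gg L^D$.

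Now let $F=\tL_W\chi$. We remove $W$ by partial summation. The difference $\Lambda-\Lambda^*$ is supported on $X^{o(1)}$ integers up to $x$, and its effect can be put into $\mathcal E_1$. We treat $\Lambda^*\chi$ as above, using the first case of \eqref{GEH}. The only main term is $y\chi^\circ(a)/\varphi(q)$, present when the primitive character $\chi^\circ$ inducing $\chi$ has conductor dividing $q$. Applying \eqref{FL2} to the least common multiple of $q$ and the modulus of $\chi$ gives the same main term for $\Lambda^\sharp\chi$. This proves \eqref{Eq}.

Trivially $\mathcal E(q)\ll xL^2/q$, so we may assume the same of $\mathcal E_1(q)$. By Cauchy's inequality, $\mathcal E_1$ contributes $\ll xL^{O(1)}R^{-1/4}\|g\|_2$ to \eqref{typeIsum}. Since $r<w$, the condition $r\mid db$ means $r\mid b$. The other terms therefore contribute $\ll xL^{O(1)}(e^{-L^{1/4}}+1/r)\|g\|_1$.
\end{proof}

\section{Properties of products of two primes}\label{sec_split}

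\begin{prop}[Splitting a prime]\label{split}
Let $W_1,W_2$ be windows, with additive convolution $W_1*W_2$. Let $\chi_1,\chi_2$ be characters to a common modulus at most $L^B$. Then
\begin{equation}\label{spliteq}
\Lambda_{W_1}\chi_1*\Lambda_{W_2}\chi_2+\one_{\chi_1=\chi_2}\,\Lambda_{W_1*W_2}\chi_1\sim0.
\end{equation}
This remains true if $\Lambda_{W_2}$, or $\Lambda_{W_1*W_2}$, or both, are replaced by the corresponding $\tL$.
\end{prop}

The last sentence follows from \eqref{spliteq} and Lemma \ref{typeI}, since windows are supported beyond $\log z$. We prove \eqref{spliteq} by finding a function $E$ of small norm which acts like the identity on the Mellin transform of the left-hand side.

Fix a smooth $\psi:\mathbf R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $i=1,2$ and complex $s$, define the following functions of a rough number $n$, extended by zero:
\begin{gather*}
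\zeta_i(s):=\chi_i(n)n^{-s},\qquad Z_i(s):=\psi\Big(\frac{\log n}\ell\Big)\chi_i(n)n^{-s},\qquad T_i(s):=\zeta_i(s)-Z_i(s),\\
M_i(s):=\mu(n)\chi_i(n)n^{-s},\qquad P_i(s):=\Lambda(n)\chi_i(n)n^{-s}.
\end{gather*}
Products of these symbols are Dirichlet convolutions, $1$ is the convolution identity, and a prime denotes $\partial/\partial s$. From $\zeta_iM_i=1$ and $\zeta_iP_i=-\zeta_i'$ we get
\begin{equation}\label{basic}
1-Z_iM_i=T_iM_i,\qquad\Theta_i:=Z_iP_i+Z_i'=-T_iP_i-T_i'.
\end{equation}
Square brackets denote divided differences. Thus $f[s_1,s_2]$ is an average of $f'$ over a segment, and $f[s_1,s_2,s_3]$ is an average of $f''/2$ over a triangle.

Let $t_1,t_2$ be real with $|t_i|\le L^{2B}$, and let $s_1,s_2$ be purely imaginary. Put
\[ \sigma:=\frac1{K\ell},\qquad\rho_i:=\sigma+\mathrm it_i,\qquad\xi_i:=\frac{|s_i-\rho_i|}\sigma\ge1. \]
We are in the \emph{close case} if $\chi_1=\chi_2$ and $|t_1-t_2|\le K^{1/4}\sigma$. There we drop the subscripts from the functions and set
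\[ \Omega:=P(s_1)P(s_2)-P[s_1,s_2],\qquad E:=(\rho_1-s_1)(\rho_1-s_2)\,Z[s_1,s_2,\rho_1]\,M(\rho_1). \]
Otherwise we are in the \emph{distant case}, and we set
\[ \Omega:=P_1(s_1)P_2(s_2),\qquad E:=\prod_{i=1,2}\big(Z_i(\rho_i)-Z_i(s_i)\big)M_i(\rho_i). \]

\begin{lemma}[Size of $E$]\label{size}
We have $|E(n)|\le\xi_1\xi_2\tau_4(n)$ and $\|E\|_1\le C_1K^{-1/8}(\xi_1\xi_2)^3$, with $C_1$ absolute.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. In the close case $|s_2-\rho_1|\le2K^{1/4}\sigma\xi_2$. The pointwise bound follows, in both cases, because $\log n\le2\ell$ on the support of $Z_i$.

For $j=1,2$, the function $(-y)^j\psi(y)e^y$ on $y\ge0$ has a smooth compactly supported extension. By Fourier inversion there are fixed Schwartz functions $\gamma_j$ with
\begin{equation}\label{fourierZ}
Z_i^{(j)}(s)=\ell^j\int_{\mathbf R}\gamma_j(\nu)\,\zeta_i(u)\,d\nu,\qquad u:=s+\frac{1+\mathrm i\nu}\ell.
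\end{equation}
Let $\operatorname{Re}s\ge0$. The function $\zeta_i(u)M_i(\rho_i)$ is multiplicative and bounded by $\tau_2$. Its value at a prime $p>w$ is $\chi_i(p)(p^{-u}-p^{-\rho_i})$. Since $|p^{-u}-p^{-\rho_i}|\le\min(2,|u-\rho_i|\log p)$, Mertens' estimates give
\begin{gather*}
\sum_{p\le z}\frac{|p^{-u}-p^{-\rho_i}|}p\le2\log(2+\ell|u-\rho_i|)+O(1),\\
\sum_{p>z}\frac{|p^{-u}|}p\ll1,\qquad\sum_{p>z}\frac1{p^{1+\sigma}}=\log K+O(1).
\end{gather*}
A multiplicative $f$ with $|f|\le\tau_4$ satisfies $\|f\|_1\ll\exp(\sum_p|f(p)|/p)$. Hence
\[ \|Z''(s)M(\rho_1)\|_1\ll\ell^2K(1+\ell|s-\rho_1|)^2. \]
In the close case $\ell|s-\rho_1|\le2\xi_1\xi_2$ on the relevant triangle, and we get $\|E\|_1\ll K^{-3/4}(\xi_1\xi_2)^3$.

In the distant case we write each difference as an integral of $Z_i'$, apply \eqref{fourierZ} twice, and bound the whole product as one multiplicative function. This gives
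\[ \|E\|_1\ll K^{-2}(\xi_1\xi_2)^3\exp\Big(\sum_{p>z}\frac{|1+\omega_p|}{p^{1+\sigma}}\Big),\qquad\omega_p:=\chi_2\overline{\chi_1}(p)\,p^{-\mathrm i(t_2-t_1)}. \]
By the Siegel--Walfisz theorem and partial summation,
\[ \sum_{p>z}\frac{\omega_p}{p^{1+\sigma}}=\one_{\chi_1=\chi_2}\int_\ell^\infty e^{-(\sigma+\mathrm i(t_2-t_1))v}\frac{dv}v+o(1). \]
If $\chi_1=\chi_2$ then $\ell|t_2-t_1|>K^{-3/4}$, so the integral is at most $\frac34\log K+O(1)$ in absolute value. As $|1+\omega_p|\le\frac32+\frac12\operatorname{Re}\omega_p$, the exponential is $\ll K^{15/8}$.
\end{proof}

We now fix $K$ so large that $16C_1K^{-1/8}\le e^{-1}$ and $4K^{-1/4}\le e^{-1}$.

Call a product of our functions \emph{short} if, for $i=1$ or $i=2$, it depends on $s_i$ only through polynomials and through values, derivatives and divided differences of the functions $Z$. Call a function a \emph{tail} if it is an average of terms $g\,T_i^{(j)}(s)$ with
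\[ j\le2,\qquad\operatorname{Re}s\ge0,\qquad|s|\ll L^{2B}\xi_1\xi_2,\qquad g(n)\ll\xi_1L^{O(1)}\tau_5(n)\quad(n\le X^2). \]

\begin{lemma}[The identity]\label{identity}
The function $(1-E)\Omega$ is a sum of $O(1)$ tails and $O(1)$ short products.
\end{lemma}

\begin{proof}
In the distant case put $U_i:=Z_i(\rho_i)M_i(\rho_i)$ and $V_i:=Z_i(s_i)M_i(\rho_i)$. Then
\[ 1-E=(1-U_1)+U_1(1-U_2)+V_1U_2+V_2(U_1-V_1). \]
Multiply by $P_1(s_1)P_2(s_2)$. By \eqref{basic} the first two terms give tails. In the other two we substitute $Z_i(s_i)P_i(s_i)=\Theta_i(s_i)-Z_i'(s_i)$. The parts with $\Theta_i$ are sums of tails, and the rest are short.

In the close case Newton's interpolation formula reads
\[ Z(\rho_1)=Z(s_1)+(\rho_1-s_1)Z[s_1,s_2]+(\rho_1-s_1)(\rho_1-s_2)Z[s_1,s_2,\rho_1]. \]
Multiplying by $M(\rho_1)$ gives
\[ 1-E=T(\rho_1)M(\rho_1)+M(\rho_1)\big(Z(s_1)+(\rho_1-s_1)Z[s_1,s_2]\big). \]
It remains to treat $Z(s_1)\Omega$ and $Z[s_1,s_2]\Omega$. The product rule, applied to $ZP=\Theta-Z'$, gives
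\[ Z(s_1)P[s_1,s_2]+Z[s_1,s_2]P(s_2)=\Theta[s_1,s_2]-Z'[s_1,s_2]. \]
Using this and $Z'(s_1)-Z[s_1,s_2]=(s_1-s_2)Z[s_1,s_1,s_2]$, we find
\begin{align*}
Z(s_1)\Omega={}&\Theta(s_1)P(s_2)-\Theta[s_1,s_2]+Z'[s_1,s_2]+\big(Z[s_1,s_2]-Z'(s_1)\big)P(s_2),\\
Z[s_1,s_2]\Omega={}&\Theta[s_1,s_2]P(s_1)-\Theta(s_1)P[s_1,s_2]\\
&-Z'[s_1,s_2]P(s_1)+Z[s_1,s_1,s_2]\big(P(s_1)-P(s_2)\big).
\end{align*}
Again the terms with $\Theta$ give tails, and all the others are short.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Put $J:=\lceil10B\log L\rceil$. Our choice of $c$ ensures $4JK\ell\le L/800$. Let $G$ be the convolution of $\one_{[-L/400,L/400]}$ with $4J$ copies of the uniform probability density on $[-K\ell,K\ell]$. Then $G=1$ on $[-L/800,L/800]$ and $G=0$ outside $[-L/200,L/200]$.

Pick $v_i\in\operatorname{supp}W_i$, put $\Gamma_i(v):=G(v-v_i)e^{-\mathrm it_iv}$, and write $\widehat f(s):=\int f(v)e^{sv}\,dv$. By Fourier inversion,
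\[ W_i=\frac1{2\pi}\int\widehat W_i(\mathrm it_i)\,\Gamma_i\,dt_i,\qquad\widehat W_i(\mathrm it)\ll_j(1+|t|/L^B)^{-j}. \]
Let $\mathcal B(W_1,W_2)$ be the left-hand side of \eqref{spliteq}, which is bilinear. The ranges $|t_i|>L^{2B}$ are negligible by \eqref{trivial}. So it suffices to show that for $|t_i|\le L^{2B}$,
\begin{equation}\label{goal}
\langle\mathcal B(\Gamma_1,\Gamma_2),F\rangle_a\ll XL^{-4B}.
\end{equation}

Define
\[ \mathcal I(f):=\frac1{(2\pi\mathrm i)^2}\iint f(s_1,s_2)\,\widehat\Gamma_1(s_1)\widehat\Gamma_2(s_2)\,ds_1\,ds_2, \]
with both integrals along the imaginary axis. Since $|\sin y/y|\le\sqrt2\,(1+y^2)^{-1/2}$,
\begin{equation}\label{decay}
|\widehat\Gamma_i(s_i)|\le L\,4^J\xi_i^{-4J}.
\end{equation}
We have $\mathcal I(P_1(s_1)P_2(s_2))=\Lambda_{\Gamma_1}\chi_1*\Lambda_{\Gamma_2}\chi_2$. Also
\[ P[s_1,s_2](n)=-\Lambda^*(n)\chi_1(n)\int_0^{\log n}e^{-s_1v-s_2(\log n-v)}\,dv, \]
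so $\mathcal I(P[s_1,s_2])=-\Lambda_{\Gamma_1*\Gamma_2}\chi_1$. Hence $\mathcal B(\Gamma_1,\Gamma_2)=\mathcal I(\Omega)$, except in the distant case with $\chi_1=\chi_2$. There $\max(\xi_1,\xi_2)\ge K^{1/4}/2$ when $s_1=s_2$. So \eqref{decay} gives $\Gamma_1*\Gamma_2\ll L^2(4K^{-1/4})^{4J}\le L^2e^{-J}$, and the extra term is acceptable by \eqref{trivial}.

Now write
\[ \Omega=E^J\Omega+\sum_{0\le j<J}E^j(1-E)\Omega \]
and apply Lemma \ref{identity}. Three kinds of terms arise.

\emph{The term $E^J\Omega$.} We have $\|\Omega\|_1\ll L^2$. Lemma \ref{size} and \eqref{decay} give
\[ \|\mathcal I(E^J\Omega)\|_1\ll L^4(16C_1K^{-1/8})^J\le L^{4-10B}. \]
By \eqref{trivial} this is acceptable in \eqref{goal}.

\emph{The terms $E^j$ times a short product.} Fix $n$, and let $s_i$ be the variable in which the product is short. The value at $n$ is entire in $s_i$. On $\operatorname{Re}s_i\le0$ it is bounded by a polynomial of degree $J+O(1)$ times $e^{2\ell(J+O(1))|\operatorname{Re}s_i|}$, and $2\ell(J+O(1))<L/50$. On the other hand $\Gamma_i$ is supported in $v>L/25$ and has $4J-1$ bounded derivatives. Moving the contour to the left shows that $\mathcal I$ vanishes on these terms.

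\emph{The terms $E^j$ times a tail.} By Lemma \ref{size} and the bound $\sum_{n\le X^2}\tau_k(n)^2/n\le(3L)^{k^2}$ with $k=4J+5$,
\[ \|E^jg\|_1\ll L^{O(1)}(\xi_1\xi_2)^{3J},\qquad\|E^jg\|_2\ll e^{O((\log L)^3)}(\xi_1\xi_2)^{J}=R^{o(1)}(\xi_1\xi_2)^J. \]
The smooth weight in the factor $T_i$, $T_i'$ or $T_i''$ has supremum and variation $\ll L^{O(1)}\xi_1\xi_2$ on $[1,X^2]$. We apply Lemma \ref{typeI} and integrate using \eqref{decay}. As $16^J=L^{O(1)}$, the total is $O(XL^{-D})$. This proves \eqref{goal}.
\end{proof}

\section{Behaviour in short intervals}

\begin{prop}\label{short}
Let $X\le Y\le XL^B$ and $L\le H\le L^B$. Let $W_1,W_2$ be windows supported within $O(1)$ of $\frac12\log Y$, and put $F:=\Lambda_{W_1}*\tL_{W_2}$. For every character $\chi$ of modulus at most $L^B$,
\[ \int_{\mathbf R}\Big|\sum_{y<n\le y+H}F(n)\chi(n)\Big|^2dy\ll YH^{2-1/50}L^5. \]
\end{prop}

\begin{proof}
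Put $T:=Y/\sqrt H$, $\delta:=\frac12\log H$ and $j_0:=\lfloor2\log Y/(5\delta)\rfloor\ll L$. For $|j|\le j_0$ define
\[ \mathcal P_j(t):=\sum_n\frac{\Lambda^*(n)\chi(n)}{n^{1+\mathrm it}}W_1(\log n-j\delta),\qquad\mathcal Q_j(t):=\sum_n\frac{\tL(n)\chi(n)}{n^{1+\mathrm it}}W_2(\log n+j\delta). \]
Their lengths are $\asymp Y^{1/2}H^{j/2}$ and $\asymp Y^{1/2}H^{-j/2}$. Write $\mathcal P_j\mathcal Q_j=\sum F_j(n)n^{-1-\mathrm it}$, so that $F_0=F\chi$ and $F_j\ll L^2$.

By the usual Parseval bound for short sums (see \cite{SV} or the proof of \cite[Lemma 14]{MR}), the integral in the statement is
\[ \ll YH^2\int_{\mathbf R}|\mathcal P_0\mathcal Q_0|^2\min\Big(1,\frac{Y^2}{H^2t^2}\Big)dt. \]
By the mean value theorem \cite[Theorem 9.1]{IK}, the range $|t|>T$ contributes $O(L^4/H)$ to the last integral. All integrals below are over subsets of $[-T,T]$.

Translating two windows in opposite directions does not change their convolution. So Proposition \ref{split} gives $f:=F_0-F_j\sim0$. Majorizing $\one_{[-T,T]}$ by a Fej\'er kernel, we get
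\[ \int|\mathcal P_0\mathcal Q_0-\mathcal P_j\mathcal Q_j|^2dt\ll T\sum_{n,a}\frac{f(n)\overline{f(n+a)}}{n(n+a)}\max\Big(0,1-T\Big|\log\frac{n+a}n\Big|\Big). \]
The terms with $a=0$ give $O(L^4H^{-1/2})$. The others have $0<|a|\ll\sqrt H$. Every truncation of $\overline f$ is a difference of two test functions, so by partial summation they give $O(L^{-2B})$ in total. We may therefore choose $j=j(t)$ separately for each $t$, at a total cost of $O(L^5H^{-1/2})$. There are three cases.

\emph{Case 1: $|\mathcal P_j|\le H^{-1/100}|\mathcal P_{j-1}|$ for some $-j_0<j\le j_0$.} We use this $j$. The polynomial $\mathcal P_{j-1}\mathcal Q_j$ has length $\asymp T$. By the mean value theorem the contribution is
\[ \ll H^{-1/50}\sum_j\int|\mathcal P_{j-1}\mathcal Q_j|^2dt\ll L^5H^{-1/50}. \]

\emph{Case 2: Case 1 fails and $|\mathcal P_{j_0}|<Y^{-1/8}$.} Then $|\mathcal P_{-j_0}|\le Y^{1/50}|\mathcal P_{j_0}|\le Y^{-1/10}$. We use $j=-j_0$. Since $\mathcal Q_{-j_0}$ has length $Y^{9/10+o(1)}$, the contribution is at most $Y^{-1/5+1/10+o(1)}$.

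\emph{Case 3: $|\mathcal P_{j_0}|\ge Y^{-1/8}$.} We use $j=j_0$. For a $1$-spaced set $\mathcal T$ of such points, the Hal\'asz--Montgomery inequality \cite[Theorem 9.6]{IK} gives
\[ \sum_{t\in\mathcal T}|\mathcal P_{j_0}(t)|^2\ll L^3\big(1+|\mathcal T|\,Y^{-2/5+o(1)}\big). \]
The left side is at least $|\mathcal T|Y^{-1/4}$, so it absorbs the second term and is $O(L^3)$. It remains to see that $\mathcal Q_{j_0}(t)\ll L^{-D}$. For $|t|\le\exp(L^{1/4})$ this follows from \eqref{PNT}. For $\exp(L^{1/4})<|t|\le X^2$ the two parts of $\tL$ are small separately. For $\Lambda^*$ this is the standard consequence of the Vinogradov--Korobov zero-free region. For $\Lambda^\sharp$, \eqref{FL1} reduces it to sums of $n^{-\mathrm it}$ over progressions of length at least $X^{1/20}$, where van der Corput's estimates apply \cite[Chapter 8]{IK}.
\end{proof}

\section{The asymptotic formula}

\subsection*{Proof of Theorem \ref{local}}

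The fundamental lemma and the Bombieri--Vinogradov theorem give
\[ \sum_{X/2<n\le X}\Lambda(n)\Lambda^\sharp(n+h)=\mathfrak S(h)\frac X2+O(XL^{-D}). \]
Powers of primes up to $w$ are negligible. So we must show that
\begin{equation}\label{target}
\sum_{X/2<n\le X}\Lambda^*(n)\tL(n+h)\ll XL^{-A}.
\end{equation}

\subsubsection*{Splitting both primes}

Put
\[ S:=L^{1000(A+3)},\qquad N:=\sqrt{XS},\qquad C:=\sqrt{X/S},\qquad\eta:=L^{-A-2}. \]
Fix a smooth $\phi\ge0$ supported in $[-1,1]$ with $\int\phi=1$. We choose four real windows:
\begin{itemize}
\item $W_1$ lies between the indicators of $[\log(N/2),\log N]$ and of its $\eta$-neighbourhood;
\item $W_2(v):=\phi((v-\log C)/\eta)$;
\item $W_3(v)$ equals $1$ for $|v-\log C|\le3$ and $0$ for $|v-\log C|\ge4$;
\item $W_4(v):=\phi(v-\log N)$.
\end{itemize}
The function $\eta^{-1}W_1*W_2$ takes values in $[0,1]$. It agrees with the indicator of $[\log(X/2),L]$ except within $2\eta$ of the endpoints. Also $W_3*W_4=1$ on $[L-2,L+2]$. Hence the sum in \eqref{target} equals
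\[ \eta^{-1}\sum_n\Lambda_{W_1*W_2}(n)\,\tL_{W_3*W_4}(n+h)+O(XL^{-A}). \]
The second factor is a test function, so Proposition \ref{split} lets us replace the first by $-\Lambda_{W_1}*\tL_{W_2}$. This is again a test function, so we may next replace the second factor by $-\Lambda_{W_3}*\tL_{W_4}$. It now suffices to prove that
\begin{equation}\label{Sigma}
\Sigma:=\sum_{m_1d_2-m_2d_1=h}f(m_1)g(m_2)\,\tL_{W_2}(d_1)\Lambda_{W_3}(d_2)\ll XL^{-2A-2},
\end{equation}
where $f:=\tL_{W_4}$ and $g:=\Lambda_{W_1}$. Here $m_1,m_2\asymp N$ and $d_1,d_2\asymp C$.

\subsubsection*{Creating an average over shifts}

In \eqref{Sigma} the numbers $d_1,d_2$ are rough and their greatest common divisor divides $h$, so they are coprime. The solutions $(m_1,m_2)$ then form one orbit under translation by $(d_1,d_2)$. Fix a smooth $\omega\ge0$, compactly supported in $(0,\infty)$, with $\omega\ge1$ on $[1/2,2]$. Cauchy's inequality gives $|\Sigma|^2\ll C^2L^4\mathcal D$, where
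\[ \mathcal D:=\sum_{d_1,d_2\in\mathbf Z}\omega\Big(\frac{d_1}C\Big)\sum_{\mathcal O}\Big|\sum_{(m_1,m_2)\in\mathcal O}f(m_1)g(m_2)\Big|^2 \]
and $\mathcal O$ runs over the orbits of solutions. We open the square, and write the second point as $(n_1,n_2)=(m_1+kd_1,m_2+kd_2)$. By symmetry $\mathcal D=\mathcal D_0+2\sum_{1\le k\ll S}\mathcal D_k$.

If $k=0$, then $m_1$ and $d_1$ are coprime and determine $m_2$ modulo $m_1$. So $\mathcal D_0\ll NCL^4=XL^4$. If $k\ge1$, then
\begin{equation}\label{neweq}
m_1n_2-n_1m_2=kh,\qquad n_1\equiv m_1\pmod k.
\end{equation}
Conversely, suppose that \eqref{neweq} holds with $m_1$ rough. Then $k\mid m_1(n_2-m_2)$, so $k\mid n_2-m_2$. The integers $d_i=(n_i-m_i)/k$ then satisfy $m_1d_2-m_2d_1=h$. Detecting the congruence by characters, we obtain
\[ \mathcal D_k=\frac1{\varphi(k)}\sum_{\chi\bmod k}\Xi_\chi(k,k), \]
where for $1\le\kappa\ll S$ we put
\[ \Xi_\chi(k,\kappa):=\sum_{m_1n_2-n_1m_2=kh}\omega\Big(\frac{n_1-m_1}{\kappa C}\Big)\chi(m_1)\overline\chi(n_1)f(m_1)g(n_2)f(n_1)g(m_2). \]
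Write $\omega(y)=\int\gamma(\nu)e^{\mathrm i\nu y}d\nu$ with $\gamma$ a Schwartz function. Then
\begin{equation}\label{sep}
\Xi_\chi(k,\kappa)=\int_{|\nu|\le L}\gamma(\nu)\sum_nF_\chi(n+kh)\overline{F_\chi(n)}\,d\nu+O(XL^{-D}),
\end{equation}
where $F_\chi:=\Lambda_{W_1}*\tL_W\chi$ and $W(v):=W_4(v)\exp(-\mathrm i\nu e^v/(\kappa C))$. Since $W^{(j)}\ll_j(LS)^j$, this is a window.

\subsubsection*{Non-principal characters}

If $\chi$ is non-principal, then $F_\chi\sim0$ by Proposition \ref{split}. Also $\overline{F_\chi}$ is a test function and $kh\le L^B$. So $\Xi_\chi(k,k)\ll XL^{-2B}$, and these characters contribute $O(SXL^{-2B})$ to $\mathcal D$.

\subsubsection*{The principal character}

The principal character equals $1$ on rough numbers, and we drop it from the notation. In $\Xi(k,\kappa)$ there are $O(\kappa X)$ pairs $(m_1,n_1)$. Each pair is coprime and leaves $O(1)$ choices for $(m_2,n_2)$. Hence $\Xi(k,\kappa)\ll\kappa XL^4$.

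Put $H_0:=\lfloor\sqrt S\rfloor$ and cut the range of $k$ into blocks $I_j:=((j-1)H_0,jH_0]$. For $k\in I_j$ and $\kappa=jH_0$, the same count gives
\[ \frac{\Xi(k,k)}k-\frac{\Xi(k,\kappa)}\kappa\ll\frac{XL^4}j. \]
Since $k/\varphi(k)=\sum_{b\mid k}\mu^2(b)/\varphi(b)$, it follows that
\begin{equation}\label{blocks}
\sum_k\frac{\Xi(k,k)}{\varphi(k)}=\sum_{j\ll S/H_0}\frac1{jH_0}\sum_{b\ll S}\frac{\mu^2(b)}{\varphi(b)}\sum_{k\in I_j,\ b\mid k}\Xi(k,jH_0)+O(H_0XL^5).
\end{equation}
We insert \eqref{sep}. The function $F$ now does not depend on $k\in I_j$, and for rough $n$,
\[ \sum_{k\in I_j,\ b\mid k}F(n+kh)=\frac1{\varphi(bh)}\sum_{\chi\bmod bh}\overline\chi(n)\sum_{m\in n+hI_j}F(m)\chi(m). \]
We apply Cauchy's inequality in $n$, and Proposition \ref{short} with $Y=XS$ and $H=hH_0$. The innermost sum in \eqref{blocks} is then $\ll XSL^{9/2}hH_0^{99/100}$. Collecting all terms,
\[ \mathcal D\ll hXS^{1-1/200}L^5,\qquad|\Sigma|^2\ll hX^2L^9S^{-1/200}\le X^2L^{-4A-6}. \]
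This proves \eqref{Sigma}, and with it Theorem \ref{local}. \qed

\subsection*{Proof of Theorem \ref{main}}

Let $c_0$ be the constant $c$ of Theorem \ref{local} for $A=1$. Fix $h$. By the upper bound sieve for triples, only $O_h(X/\log^3X)$ prime pairs $p,p+h$ with $p\le X$ have another prime between them. Proper prime powers are negligible. So whenever Theorem \ref{local} applies, the interval $(X/2,X]$ contains $(\mathfrak S(h)/2+o(1))X/\log^2X$ primes $p_n$ with $p_{n+1}-p_n=h$.

For the first part take $x=\exp\exp(c_0/\varepsilon)>x_0(\varepsilon)$. Then $\varepsilon=c_0/\log\log x$, so the theorem applies, and $X\to\infty$ as $\varepsilon\to0$. For the second part we sum over dyadic intervals. \qed

\section{Further remarks}

\begin{itemize}
\item We have not shown that the usual generalized Elliott--Halberstam conjecture, with no bound on $x_0(\varepsilon)$, implies $H_1=2$. Proposition \ref{split} gains a factor exponential in $1/\varepsilon$, and the rest of the proof loses a fixed power of $\log x$. The choice $\varepsilon\asymp1/\log\log x$ balances the two.
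\item We expect the exponential rate to be optimal. Heuristically, $(-2)^{\Omega(n)}$ restricted to integers without small prime factors has very small Type I sums but violates \eqref{spliteq}. Here $\Omega(n)$ counts prime factors. This suggests that removing the uniformity altogether needs a different idea.
\item The exponent $4$ in the definition of $R$ comes from the crude bound for $\|E^jg\|_2$, and we have not tried to optimize it or $c_0$. The implied constants are ineffective because of Siegel's theorem.
\item The determinant equation is special to two shifts. The argument gives no information on $H_m$ for $m\ge2$.
\end{itemize}

\end{document}
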